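\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Problem}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Proof}{\noindent\emph{Proof. }}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{Navigating in families: Lipschitz fillings in \\ $\SL_N(\Z)$ and other arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\SL_N(\Z)$ is Lipschitz $(N-3)$-connected on the large scale. More generally, let $\Lambda$ be a non-uniform arithmetic lattice or approximate lattice, over any global field, in a product of symmetric spaces and Euclidean buildings of total rank $k\geq 2$. We show that spheres of dimension at most $k-2$ near an orbit of $\Lambda$ bound balls near that orbit, with the Lipschitz constant multiplied by a bounded factor, and that this fails in dimension $k-1$. It follows that words of linearly bounded length in $\SL_N(\Z)$ can be chosen to fellow-travel along any $(N-3)$-dimensional family of matrices, that for $k\geq 3$ every relation of length $n$ in the lattice is filled by an $n\times n$ grid, and that these approximate lattices are undistorted.

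\medskip
\footnotesize{\noindent\textbf{2020 Mathematics Subject Classification: 20F65, 22E40} \\
\emph{Key words and phrases:} special linear, normal form, Lipschitz connectivity, approximate lattice, percolation}
\end{abstract}

\section{Introduction}

Our subject is how continuously one can choose short words for the elements of $\SL_N(\Z)$, for $N\geq 3$, and the corresponding question for other arithmetic groups.

Write $\ell(M)$ for the word length of $M\in\SL_N(\Z)$ in the elementary matrices $e_{ij}$. Riley \cite{Riley} constructed a normal form whose length is linearly bounded in $\ell(M)$, hoping to use it on Thurston's claim that $\SL_N(\Z)$ has a quadratic Dehn function for $N\geq 4$. He also pointed to an obstacle. By a theorem of Epstein and Thurston \cite[Chapter 10]{Epstein}, no normal form of linearly bounded length fellow-travels. We show that the obstacle is absent from all families of fewer than $N-2$ parameters.

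\bigskip\noindent\textbf{Theorem~\ref{words}}
\emph{Fix $N\geq 3$ and $c\geq 1$. There exists $L$ such that if $f:\Z^{N-3}\to\SL_N(\Z)$ sends adjacent points to matrices at word distance at most $c$, then there are words $w_y$ representing $f(y)$, of length at most $L\,\ell(f(y))$, such that $w_y$ and $w_{y'}$ synchronously $L$-fellow-travel whenever $y$ and $y'$ are adjacent.}

\bigskip\noindent
For large $c$ this is false with $\Z^{N-2}$ in place of $\Z^{N-3}$; see Section~\ref{sharp section}.

Behind this lies a geometric theorem, whose setting we now fix. Let $F$ be a global field with ring of adeles $\A$, and let $\GG$ be a simply connected, absolutely almost simple, $F$-isotropic group. Let $S$ be a finite non-empty set of places. Write $\GG(\A)=G\times G'$, where $G=\prod_{v\in S}G_v$ and $G_v=\GG(F_v)$. Fix a compact neighbourhood $U$ of the identity in $G'$, and define
$$\Lambda\ :=\ \GG(F)\cap(G\times U),$$
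regarded as a subset of $G$. If $S$ contains the archimedean places and $U$ is a subgroup, then $\Lambda$ is an $S$-arithmetic lattice. Examples are $\SL_N(\Z)$, $\SL_N(\Z[1/p])$ and $\SL_N(\mathbb F_p[t])$. By Margulis' arithmeticity theorem, every irreducible non-uniform lattice in a higher-rank, centre-free semisimple Lie group without compact factors arises this way, up to isogeny and commensurability. In general $\Lambda$ is an \emph{arithmetic approximate lattice} \cite{HW}.

Let $X$ be the product of the symmetric spaces and Bruhat--Tits buildings of the $G_v$. Its rank is $k=\sum_{v\in S}\mathrm{rank}_{F_v}\GG$, and we assume $k\geq 2$. Fix $o\in X$, a special vertex in each building factor. The \emph{depth} of $x\in X$ is $h(x):=d(x,\Lambda o)$, and $X(s):=\{x\mid h(x)\leq s\}$.

\bigskip\noindent\textbf{Theorem~\ref{main}}
\emph{There exists $L$, and for every $s\geq0$ there exists $s'$, such that for $0\leq n\leq k-2$ every Lipschitz map $f:S^n\to X(s)$ extends to a map $B^{n+1}\to X(s')$ with Lipschitz constant at most $L\,\Lip(f)$.}

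\bigskip\noindent
Theorem~\ref{sharp} shows that the conclusion always fails for $n=k-1$.

The case $n=0$ for lattices is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}. For approximate lattices that case is already new. Hartnick and Witzel \cite{HW} ask whether approximate lattices are undistorted, and it answers this for those above. We record the consequence with two others.

\bigskip\noindent\textbf{Corollary~\ref{consequences}}
\emph{\emph{(i)} There are a finite set $\Theta\subset\Lambda^{-1}\Lambda$ and a constant $L$ such that any $\gamma,\gamma'\in\Lambda$ are joined within $\Lambda$ by at most $L(1+d(\gamma o,\gamma'o))$ right multiplications by elements of $\Theta$.}

\emph{\emph{(ii)} If $\Lambda$ is a group and $k\geq3$, there exists $L$ such that every loop of length $n$ in its Cayley graph is the base of an $n\times n$ grid of elements of $\Lambda$, constant on its other three sides, in which neighbours are at word distance at most $L$.}

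\emph{\emph{(iii)} Every asymptotic cone of $\Lambda o$ is Lipschitz $(k-2)$-connected.}

\bigskip
We turn to earlier work. Thurston's claim was proved by Young \cite{Young13} for $N\geq 5$ and by Leuzinger and Young \cite{LY} in general. The latter paper bounds filling \emph{volumes} sharply below the rank for lattices in Lie groups. The $S$-arithmetic analogue is conjectured in \cite{BW,BEW}. Part (ii) contains a quadratic bound on area, but its point is the shape of the diagram.

Lipschitz connectivity is the hypothesis from which Young \cite{Young14} derives volume estimates, and we know of no converse. Even for loops, what is known to follow from a quadratic isoperimetric inequality is the existence of H\"older extensions \cite{LWY}. Lipschitz connectivity has been established for certain horospheres \cite{Young14,LY17}, which deals with lattices of $\mathbb Q$-rank one in Lie groups. As far as we know, Theorem~\ref{main} is new for loops in $\SL_N(\Z)$ for every $N\geq4$.

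Our starting point, taken from \cite{LY}, is to push a filling far out towards randomly chosen chambers at infinity. In \cite{LY} the result has logarithmic depth. It is then retracted, at a cost that is bounded only on average. We never retract. Instead we build a filling with one spare dimension, which is possible below the rank, and make it non-degenerate (Section~\ref{cone section}). Mixing (Section~\ref{mixing section}) then confines its deep points to well-separated islands, and in the spare direction there is a Lipschitz graph that misses them all (Section~\ref{island section}). The islands and their analysis are adapted from multi-scale arguments in percolation \cite{DRS,Sznitman}. The graph is in the spirit of Lipschitz percolation \cite{DDGHS}.

The argument depends on the ambient group $G$, so it leaves the following open.

\begin{Problem}
Does every finitely presented group with quadratic Dehn function have the grid property of Corollary~\ref{consequences}\emph{(ii)}?
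\end{Problem}

\noindent We make no progress on the problems in \cite{Riley} about uniform diameter bounds for $\SL_N(\mathbb F_p)$.

\medskip\noindent\emph{Conventions.} Positive constants $C$ and $\delta$ depend only on $X$ and $\Lambda$, and may change from line to line. We write $|g|:=d(o,go)$. We fix $\kappa$ such that every point of $X$ is within $\kappa$ of $Go$. The stabilizer of $o$ is $K=\prod_v K_v$.

\section{Straightening simplices at infinity}\label{cone section}

This section supplies non-degenerate simplices spanned by $k$ arbitrary chambers. It is the only place where the rank limits the dimension.

The Tits boundary of the CAT(0) space $X$ is a spherical building of dimension $k-1$ \cite{KL}. So the Euclidean cone $\CC$ over it is CAT(0), and any two points of $\CC$ lie in an \emph{apartment}. An apartment has its origin at the cone point and is identified with $\fa=\R^k$ up to the Weyl group $W$. Folding gives a $G$-invariant \emph{type} map $\theta$ from $\CC$ to the closed positive chamber $\fa^+$. For a chamber $c$ at infinity and $p\in\fa^+$, let $p^c$ be the point of type $p$ in the cone over $c$.

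For $x\in X$ and $q\in\CC$, let $\exp_xq$ be the point at distance $|q|$ from $x$ on the ray in direction $q$. Then $g\exp_xq=\exp_{gx}gq$, and
\begin{equation}\label{exp}
|\theta(q)-\theta(q')|-d(x,x')\ \leq\ d(\exp_xq,\exp_{x'}q')\ \leq\ d(q,q')+d(x,x').
\end{equation}
The upper bound comes from convexity of the metric \cite[II.8, II.9]{BH}. The lower bound holds because the $\fa^+$-valued distance from $x$ to $\exp_xq$ is $\theta(q)$, and this distance is 1-Lipschitz in each variable \cite[\S2]{KLP}.

\begin{lemma}\label{straight}
There are $p_1,\dots,p_k\in\fa^+$, a constant $P$, and for each $k$-tuple $c=(c_1,\dots,c_k)$ of chambers a map $q_c:[0,\infty)^k\to\CC$, with the following properties.
\begin{itemize}
\item[(a)] $q_{gc}=gq_c$ for $g\in G$, and $q_c(\beta)$ does not depend on $c_i$ when $\beta_i=0$.
\item[(b)] $q_c(0)=0$ and $d(q_c(\beta),q_c(\beta'))\leq P|\beta-\beta'|_1$.
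\item[(c)] For each $\beta$ there exists $w\in W^k$ with $\theta(q_c(\beta))=\sum_i\beta_iw_ip_i$.
\item[(d)] $|\sum_i\beta_iw_ip_i|\geq|\beta|_1$ for all $\beta\in\R^k$ and $w\in W^k$.
\end{itemize}
\end{lemma}

\Proof For each $w\in W^k$, the determinant of $(w_1p_1,\dots,w_kp_k)$ is a non-zero polynomial in the $p_i$. Choose the $p_i$ in $\fa^+$ so that none of these polynomials vanishes, and scale them up to get (d). Let $P:=\max|p_i|$.

For $q,q'\in\CC$, let $q\oplus q'$ be twice their midpoint. This is their vector sum in any apartment containing both. So $q\oplus0=q$, and $\theta(q\oplus q')\in W\theta(q)+W\theta(q')$. As $\CC$ is CAT(0), the operation is 1-Lipschitz in each variable. Define
$$q_c(\beta)\ :=\ \bigl(\cdots(\beta_1p_1^{c_1}\oplus\beta_2p_2^{c_2})\oplus\cdots\bigr)\oplus\beta_kp_k^{c_k}.$$
Then (a), (b) and (c) follow by induction on the number of summands. \qed

The point $\exp_x(q\oplus q')$ is the limit, as $j\to\infty$, of the point a fraction $2/j$ of the way from $x$ to the midpoint of $\exp_x(jq)$ and $\exp_x(jq')$. So $q_c(\beta)$ is a Borel function of $c$ for the cone topology, and the events considered below are measurable.

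\section{Mixing}\label{mixing section}

Let $Z:=\GG(F)\backslash\GG(\A)$, with invariant probability measure $\mu$. Let $\pi$ be the representation on $L^2(Z)$ by right translation, and let $\pi_0$ be its restriction to the functions of mean zero. We use two classical facts. Strong approximation says that $\GG(F)G_v$ is dense in $\GG(\A)$ for every place $v$ \cite[II.6.8]{Margulis}, so $G_v$ is ergodic on $Z$. The Howe--Moore theorem \cite{HM} says that the matrix coefficients of a unitary representation of $G_v$ without invariant vectors vanish at infinity. So $G_v$ is mixing on $Z$, and also on $Z\times Z$.

For $b\geq1$, let $V_{b,v}$ be the set of elements of $G_v$ that move each point of the $b$-ball about $o_v$ by at most $e^{-b}/|S|$. Let $V_b:=\prod_vV_{b,v}$. This set is compact and symmetric, and its elements move each point of $B(o,b)$ by at most $e^{-b}$. In a matrix realization of $G_v$, conjugation by $g$ distorts the distance to the identity by a factor of at most $e^{C(1+|g|)}$. So $V_b$ contains a ball of radius $e^{-Cb}$ about the identity, and has Haar measure at least $e^{-Cb}$. Let $T_b$ be the average of $\pi(u)$ over $u\in V_b$.

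\begin{prop}\label{mixing}
For $\phi,\psi\in L^2(Z)$, $g\in G$ and $b\geq1$,
$$\Bigl|\langle\pi(g)T_b\phi,T_b\psi\rangle-\int\phi\int\bar\psi\,\Bigr|\ \leq\ e^{Cb-\delta|g|}\,\|\phi\|_2\|\psi\|_2.$$
\end{prop}

This is a form of the strong spectral gap (compare \cite{Clozel,AGP}). To cover all global fields at once, we derive it from the case of $\SL_2$ in two lemmas. The first is the restriction argument of Burger and Sarnak \cite{BS}.

\begin{lemma}\label{gap}
The representation of $G_v$ on $L^2_0(Z\times Z)$ has no almost invariant vectors.
\end{lemma}

\Proof As $\GG$ is isotropic, there is an $F$-homomorphism $\SL_2\to\GG$ with finite kernel \cite[7.2]{BT}. It maps $Z_1:=\SL_2(F)\backslash\SL_2(\A)$ equivariantly to $Z$. Put $H:=\SL_2(F_v)$.

The representation of $H$ on $L^2_0(Z_1)$ is strongly $L^p$ for some finite $p$: on a dense subspace its matrix coefficients are in $L^p(H)$. This follows from \cite{GJ} for number fields and \cite{Drinfeld} for function fields, the continuous spectrum being tempered. So $L^2_0(Z_1^2)$ is strongly $L^p$ too, and has no almost invariant vectors. Let $1-\Delta$ be convolution by a symmetric probability density on $H$ with compact, generating support. Then $\Delta^2\geq\varepsilon\Delta$ on $L^2(Z_1^2)$ for some $\varepsilon>0$. We transfer this inequality to $Z^2$.

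Let $\phi\in C_c(Z^2)$ and $\psi:=\bar\phi\cdot(\Delta^2-\varepsilon\Delta)\phi$. Take a non-archimedean place $v'\neq v$ and a compact open subgroup $J$ of $G_{v'}^2$. For $a\in G_{v'}$ define
$$\psi_a(z)\ :=\ \int_J\psi\bigl(zj(a,a)\bigr)\,dj.$$
Since $j(a,a)$ commutes with $H$, the inequality on $Z_1^2$ gives $\int_{Z_1^2}\psi_a\geq0$. As $a\to\infty$, mixing shows that $\psi_a$ tends weakly to the constant $\int_{Z^2}\psi$. The $\psi_a$ are uniformly bounded. They are also equicontinuous, because they are $J$-invariant and translations at the other places commute with $j(a,a)$. So the convergence is pointwise, and $\int_{Z^2}\psi\geq0$.

Thus $\Delta^2\geq\varepsilon\Delta$ on $L^2(Z^2)$. The kernel of $\Delta$ consists of $H$-invariant functions, which are constant by mixing. So $\Delta\geq\varepsilon$ on $L^2_0(Z^2)$. \qed

\begin{lemma}\label{decay}
If a unitary representation $\sigma$ of $G_v$ has no almost invariant vectors, then there are $C',\delta'>0$ such that $|\langle\sigma(g)\xi,\eta\rangle|\leq C'e^{-\delta'|g|}$ for all $K_v$-invariant unit vectors $\xi$ and $\eta$.
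\end{lemma}

\Proof For archimedean $v$, the representation is strongly $L^p$ for some finite $p$ \cite{Cowling,Moore}, and the bound follows from \cite{CHH}.

Suppose $v$ is non-archimedean. Let $A^+$ be the monoid of values of dominant cocharacters of a maximal split torus at a uniformizer. It is finitely generated, and $G_v=G_0A^+G_0$ for some compact set $G_0$. Take a compact open subgroup $J$ with an Iwahori factorization, small enough to fix the translates of $K_v$-invariant vectors by $G_0^{\pm1}$. Let $e_J$ be the projection onto the $J$-invariant vectors. The factorization shows that $t(a):=e_J\sigma(a)e_J$ is multiplicative on $A^+$. So it suffices to show that $t(a)$ has spectral radius less than 1 when $a\neq1$.

If not, there are $J$-invariant unit vectors $\xi_j$ and a scalar $\zeta$ of modulus 1 with $t(a)\xi_j-\zeta\xi_j\to0$. As $\sigma(a)$ is unitary, $\sigma(a)\xi_j-\zeta\xi_j\to0$. In an ultrapower, the $\xi_j$ define a $J$-invariant eigenvector of $a$. It generates a continuous representation of $G_v$, so it is $G_v$-invariant by Howe--Moore. A compact set is covered by finitely many cosets of $J$, so $\sigma$ has almost invariant vectors, a contradiction. \qed

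\noindent\emph{Proof of Proposition~\ref{mixing}.} We must bound the norm of $T_b\pi(g)T_b$ on $L^2_0(Z)$. This operator is a product of commuting contractions, one for each place in $S$. Choose $v$ with $|g_v|\geq|g|/|S|$. The factor at $v$ is $\pi_0(\nu)$, where $\nu$ is the law of $ug_vu'$ for independent uniform $u,u'\in V_{b,v}$.

Define $\nu'$ in the same way from the set $\{u\in G_v\mid |u|\leq1\}$. Then $\nu\leq e^{Cb}\nu'$, and $\nu'$ is bi-$K_v$-invariant. Let $\sigma:=\pi_0\otimes\bar\pi_0$. For unit vectors $\phi$ and $\psi$,
$$|\langle\pi_0(\nu)\phi,\psi\rangle|^2\ \leq\ e^{Cb}\int|\langle\pi_0(x)\phi,\psi\rangle|^2\,d\nu'(x)\ \leq\ e^{Cb}\|\sigma(\nu')\|.$$
Since $\sigma$ is contained in $L^2_0(Z^2)$, the two lemmas give $\|\sigma(\nu')\|\leq Ce^{-\delta|g_v|}$. \qed

\section{Confining the deep points to islands}\label{island section}

We show that, in a randomly translated copy of a Euclidean set, the deep points are sparse, and that Lipschitz graphs can avoid sparse sets.

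Let $d:=k+1$. Given $R_0\geq100$, define $R_{i+1}:=R_i^{3/2}$. For a finite set $\BB\subset\R^d$, put $\BB^{(0)}:=\BB$ and
$$\BB^{(i+1)}\ :=\ \{\omega\in\BB^{(i)}\ \mid\ R_i^{5/4}\leq|\omega-\omega'|\leq R_{i+1}\text{ for some }\omega'\in\BB^{(i)}\}.$$
These operations respect inclusion. Whether $\omega\in\BB^{(i)}$ depends only on the part of $\BB$ within $R_1+\dots+R_i\leq2R_i$ of $\omega$. Call $\BB$ \emph{$\rho$-sparse} if $\BB^{(i)}$ is empty for some $i$ with $R_i\leq\rho$. Subsets of $\rho$-sparse sets are $\rho$-sparse.

\begin{prop}\label{sparse}
There is a constant $A_0$ such that, for every $L\geq1$ and every sufficiently large $R_0$, there are $s_*$ and $r_*$ with the following property. Let $r\geq r_*$ and $x_0\in X(r)$. Then there is a random element $g\in G$, moving no point of $B(x_0,r)$ by more than 1, such that whenever $\Sigma\subset\R^d$ is 1-separated and of diameter at most $Lr$, and points $y_\omega\in X$ \emph{(}$\omega\in\Sigma$\emph{)} satisfy
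\begin{equation}\label{family}
|\omega-\omega'|\ \leq\ d(y_\omega,y_{\omega'})\ \leq\ L|\omega-\omega'|,\qquad d(x_0,y_\omega)\ \geq\ A_0r,
\end{equation}
the set $\{\omega\mid h(gy_\omega)>s_*\}$ is $\sqrt r$-sparse with probability at least $1-r^{-1/4}$.
\end{prop}

\noindent The law of $g$ does not depend on the family $(y_\omega)$.

\medskip
\Proof Fix an open symmetric neighbourhood $U_0$ of the identity in $G'$ with $U_0^2\subset U$. For $z=\GG(F)(g,u)\in Z$ and $y\in X$, define
$$D(z,y)\ :=\ \inf\{d(gy,\gamma o)\ \mid\ \gamma\in\GG(F)\cap(G\times uU_0)\}.$$
This does not depend on the representative $(g,u)$, and it is finite by strong approximation. It is 1-Lipschitz in $y$, and $D(za,y)=D(z,ay)$ for $a\in G$. If $u\in U_0$, then
\begin{equation}\label{hD}
h(gy)\ \leq\ D(z,y).
\end{equation}

\emph{Step 1: the random element.} Choose $a_0\in G$ with $d(a_0o,x_0)\leq\kappa$. Take $u_1,u_2\in V_{2r}$ and $u\in U_0$, independent and uniform. Let
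$$g:=a_0u_1u_2a_0^{-1},\qquad z_*:=\GG(F)(a_0u_1u_2,u).$$
For large $r$, the element $g$ moves the points of $B(x_0,r)$ by at most 1. The density of $z_*$ is $T_{2r}\phi$, where $\phi$ is the density of $\GG(F)(a_0u_1,u)$.

Two points of $a_0V_{2r}\times U_0$ with the same image in $Z$ differ by an element of $\GG(F)\cap(a_0V_{2r}^2a_0^{-1}\times U_0^2)$. Conjugate by an element $\gamma\in\Lambda$ with $d(\gamma o,x_0)\leq r$. This carries that set into $\{|x|\leq2r+C\}\times U^{-1}U_0^2U$, which contains at most $e^{Cr}$ points of the discrete group $\GG(F)$. As $V_{2r}$ has measure at least $e^{-Cr}$, we get $\|\phi\|_2\leq e^{Cr}$.

Put $y'_\omega:=a_0^{-1}y_\omega$ and $\BB(z,s):=\{\omega\mid D(z,y'_\omega)>s\}$. By (\ref{hD}), it suffices to show that $\BB(z_*,s_*)$ is sparse with the stated probability.

\emph{Step 2: smoothing.} Let $\EE_i(\omega,s):=\{z\mid\omega\in\BB(z,s)^{(i)}\}$. Choose $a_\omega\in G$ with $d(a_\omega o,y'_\omega)\leq\kappa$. Choose $s_0$ so that $\mu\{z\mid D(z,o)>s_0-\kappa\}\leq R_0^{-4d}$. Set $s_{i+1}:=s_i+2^{-i}$ and $s_*:=s_0+2$.

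Let $f_{i,\omega}$ be the indicator function of $\EE_i(\omega,s_i)a_\omega$. Membership of $z$ in $\EE_i(\omega,s)a_\omega$ is a monotone condition on the values $D(z,a_\omega^{-1}y'_{\omega'})$ with $|\omega-\omega'|\leq2R_i$. Suppose $b\geq3LR_i$. Then these points $a_\omega^{-1}y'_{\omega'}$ lie in $B(o,b)$. So replacing $z$ by a point of $zV_b$ changes the values by at most $e^{-b}\leq2^{-i}$. Therefore
\begin{equation}\label{smooth}
\mathbf 1_{\EE_i(\omega,s_{i+1})}\ \leq\ \pi(a_\omega)T_bf_{i,\omega}.
\end{equation}

\emph{Step 3: induction on scales.} We claim that for all $i$ and $\omega$,
\begin{equation}\label{claim}
\mu(\EE_i(\omega,s_i))\ \leq\ R_i^{-4d}.
\end{equation}
For $i=0$ this follows from the choice of $s_0$ and the invariance of $\mu$. Assume it for $i$. If $|\omega-\omega'|\geq R_i^{5/4}$, then $|a_{\omega'}^{-1}a_\omega|\geq R_i^{5/4}-2\kappa$ by (\ref{family}). So (\ref{smooth}) and Proposition~\ref{mixing}, with $b=3LR_i$, give
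$$\mu\bigl(\EE_i(\omega,s_{i+1})\cap\EE_i(\omega',s_{i+1})\bigr)\ \leq\ R_i^{-8d}+e^{3CLR_i-\delta(R_i^{5/4}-2\kappa)}\ \leq\ 2R_i^{-8d},$$
provided $R_0$ is large in terms of $L$. The event $\EE_{i+1}(\omega,s_{i+1})$ is a union of at most $CR_{i+1}^d$ such intersections. Its measure is thus at most $2CR_i^{-13d/2}\leq R_i^{-6d}=R_{i+1}^{-4d}$. This proves (\ref{claim}).

\emph{Step 4: from $\mu$ to $z_*$.} Choose $i$ with $R_i\leq\sqrt r<R_{i+1}$, so that $R_i>r^{1/3}$. For large $r$ we may take $b=2r$ in (\ref{smooth}). Also $|a_\omega|\geq A_0r-2\kappa$. So the probability that $z_*\in\EE_i(\omega,s_*)$ is at most
$$\langle\pi(a_\omega)T_{2r}f_{i,\omega},T_{2r}\phi\rangle\ \leq\ R_i^{-4d}+e^{Cr-\delta(A_0r-2\kappa)}.$$
Here $C$ and $\delta$ do not depend on $L$ or $R_0$. Fix $A_0$ so that the last term is at most $e^{-r}$ for large $r$. Summing over the at most $C(Lr)^d$ points of $\Sigma$, we find that $\BB(z_*,s_*)^{(i)}$ is non-empty with probability at most $C(Lr)^d(r^{-4d/3}+e^{-r})$. For large $r$ this is at most $r^{-1/4}$. \qed

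Now write $\R^d=\R^k\times\R$, with coordinates $(t,y)$, and call the image of a set in $\R^k$ its \emph{shadow}.

\begin{lemma}\label{graph}
Given $M$, the following holds for all sufficiently large $R_0$. Let $\BB_\alpha\subset\R^d$ be finitely many finite sets, with $\BB_\alpha$ being $\rho_\alpha$-sparse. Suppose the indices have colours in $\{1,\dots,M\}$, and that $d(\BB_\alpha,\BB_{\alpha'})>\max\{\rho_\alpha,\rho_{\alpha'}\}$ for distinct indices of the same colour. Then there is a 1-Lipschitz function $u:\R^k\to\R$ whose graph is at distance greater than 1 from every $\BB_\alpha$. Moreover, if $u(t)\neq0$, there is an index $\alpha$ such that $|u(t)|\leq\rho_\alpha$ and $t$ is within $\rho_\alpha$ of the shadow of $\BB_\alpha$.
\end{lemma}

\Proof Let $I_{j,c}$ be the union of the sets $\BB_\alpha^{(j)}\setminus\BB_\alpha^{(j+1)}$ over the indices $\alpha$ of colour $c$. The $I_{j,c}$ cover all the $\BB_\alpha$. If $\alpha$ contributes to $I_{j,c}$, then $R_{j+1}\leq\rho_\alpha$. So the distance between two points of $I_{j,c}$ is either less than $R_j^{5/4}$ or greater than $R_{j+1}$. Hence $I_{j,c}$ splits into \emph{islands} of diameter less than $R_j^{5/4}$ that are more than $R_{j+1}$ apart.

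Give $I_{j,c}$ the \emph{margin} $e:=10^cR_j^{5/4}$ and the \emph{width} $\rho:=R_{j+1}/10$. Take $R_0$ so large that $e\leq\rho$ always, that any two margins differ by a factor of at least 10, and that the sum of $4e/\rho$ over all $(j,c)$ is at most 1. This is possible because $e/\rho=10^{c+1}R_j^{-1/4}$.

Start with $u=0$, and treat the non-empty $I_{j,c}$ in order of decreasing margin. Call an island of $I_{j,c}$ \emph{near} if it contains a point with $|y-u(t)|\leq e$. Let $\Pi$ be the shadow of the union of the near islands. If $\Pi$ is non-empty, replace $u$ by
$$\tilde u(t)\ :=\ u(t)+4e\max\{0,\ 1-d(t,\Pi)/\rho\}.$$
This adds at most $4e/\rho$ to the Lipschitz constant, which therefore never exceeds 1.

We check that $|y-\tilde u(t)|\geq e$ for all $(t,y)\in I_{j,c}$. On a near island, $|y-u(t)|\leq e+2R_j^{5/4}\leq2e$, so $\tilde u(t)-y\geq2e$. Suppose $(t,y)$ is on another island. If $d(t,\Pi)\geq\rho$, then $\tilde u(t)=u(t)$ and we are done. Otherwise some $(t',y')$ on a near island has $|t-t'|<\rho$. Then $|y-y'|\geq9\rho$ and $|y'-u(t)|\leq2e+\rho$, so $|y-\tilde u(t)|\geq8\rho-6e\geq e$.

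All later steps together change the function by at most $4e/9$. So the final graph is at vertical distance at least $e/2\geq5$ from $I_{j,c}$, and thus at distance greater than 1. Finally, suppose the first step to change $u(t)$ has margin $e$ and width $\rho$. Then $|u(t)|\leq5e\leq R_{j+1}$, and $t$ is within $\rho$ of the shadow of some $\BB_\alpha$ with $\rho_\alpha\geq R_{j+1}$. \qed

\section{The filling theorem}

We now combine the three preceding sections.

\begin{thm}\label{main}
There exists $L$, and for every $s\geq0$ there exists $s'$, such that for $0\leq n\leq k-2$ every Lipschitz map $f:S^n\to X(s)$ extends to a map $B^{n+1}\to X(s')$ with Lipschitz constant at most $L\,\Lip(f)$.
\end{thm}

\Proof Let $m:=n+1\leq k-1$, and replace the ball by a cube $Q\subset\R^m\subset\R^k$. Coning off along geodesics extends $f$ to a map $x:Q\to X$ with Lipschitz constant at most $C\,\Lip(f)$. Rescale $Q$ so that $x$ is 1-Lipschitz and the side of $Q$ is $C\,\Lip(f)$. It suffices to find an extension of bounded depth whose Lipschitz constant is bounded independently of $s$.

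Let $r_0\geq s$ be a large number, to be chosen last. If the side of $Q$ is at most $r_0$, then $x$ itself will do. So assume it is larger. Define $r(t):=r_0+d(t,\partial Q)$, so that $h(x(t))\leq r(t)$.

\medskip
\emph{Step 1: a Whitney triangulation.} Cut $Q$ into the maximal dyadic subcubes whose diameter is at most the minimum of $r$ on them. The diameter of each is comparable to the values of $r$ on it. Their minimal faces form a cell structure. Take its barycentric subdivision, and give the centre of each $j$-cell the label $j+1$. Each $m$-simplex then has one vertex of each label $1,\dots,m+1\leq k$. Ordering barycentric coordinates by label, and padding with zeros, gives a continuous map $\lambda:Q\to[0,1]^k$.

For an $m$-simplex $\tau$, let $r_\tau:=\max_\tau r$. Then $r\geq r_\tau/2$ on $\tau$, and $\tau$ has diameter at most $r_\tau$. Up to scaling only finitely many shapes occur, so $r_\tau\lambda$ is $C$-biLipschitz on $\tau$. Call $\tau$ and $\tau'$ \emph{neighbours} if $d(\tau,\tau')\leq\sqrt{r_\tau}+\sqrt{r_{\tau'}}$. For large $r_0$, neighbours have comparable sizes. So, by volume, each $\tau$ has at most $M_0$ neighbours, itself included, where $M_0$ depends only on $m$.

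\medskip
\emph{Step 2: a filling with a spare dimension.} Let
$$\Omega:=\{(t,y)\mid t\in Q,\ |y|\leq r(t)\}\subset\R^d,$$
and let $\Omega_\tau$ be the part over $\tau$. For a constant $A$, define
$$\beta(t,y)\ :=\ A\,(2r(t)+y)\,\lambda(t).$$
We can recover $2r(t)+y$ as $|\beta|_1/A$, and $\lambda(t)$ as $\beta/|\beta|_1$. As $2r(t)+y$ is comparable to $r_\tau$ on $\Omega_\tau$, it follows that $\beta/A$ is $C$-biLipschitz there. Fix $A\geq2(A_0+1)$ large enough that $|\beta(\omega)-\beta(\omega')|_1\geq2|\omega-\omega'|$ on every $\Omega_\tau$.

Suppose $c$ assigns a chamber to each vertex. Let $c_\tau$ be the tuple of chambers at the vertices of $\tau$, ordered by label and padded arbitrarily. For $\omega=(t,y)\in\Omega_\tau$, define
$$\Phi_c(\omega)\ :=\ \exp_{x(t)}q_{c_\tau}(\beta(\omega)).$$
By Lemma~\ref{straight}(a), these maps agree on overlaps. By Lemma~\ref{straight}(b) and (\ref{exp}), they are $L_1$-Lipschitz on each $\Omega_\tau$, for a constant $L_1\geq3$ that does not depend on $c$, $s$ or $r_0$.

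Take a maximal 1-separated subset $\Sigma_\tau$ of $\Omega_\tau$. For $w\in W^k$, put
$$\Sigma_{\tau,w}(c)\ :=\ \Bigl\{\omega\in\Sigma_\tau\ \Bigm|\ \theta\bigl(q_{c_\tau}(\beta(\omega))\bigr)=\sum_i\beta_i(\omega)w_ip_i\Bigr\}.$$
These sets cover $\Sigma_\tau$ by Lemma~\ref{straight}(c). They are unchanged when $c$ is replaced by $gc$. For $\omega,\omega'$ in one of them, Lemma~\ref{straight}(d) and (\ref{exp}) give
$$d(\Phi_c(\omega),\Phi_c(\omega'))\ \geq\ |\beta(\omega)-\beta(\omega')|_1-|\omega-\omega'|\ \geq\ |\omega-\omega'|.$$
Fix a point $x_\tau\in x(\tau)$. Then $x_\tau\in X(r_\tau)$ and $x(\tau)\subset B(x_\tau,r_\tau)$. On $\Omega_\tau$ we have
$$d(x_\tau,\Phi_c(\omega))\ \geq\ Ar_\tau/2-r_\tau\ \geq\ A_0r_\tau.$$
So for every $c$ and $w$, the points $\Phi_c(\omega)$ with $\omega\in\Sigma_{\tau,w}(c)$ satisfy (\ref{family}), with $L=L_1$, $x_0=x_\tau$ and $r=r_\tau$.

Choose $R_0$ large enough for Proposition~\ref{sparse} with $L=L_1$, and for Lemma~\ref{graph} with $M=M_0|W|^k$. This determines $s_*$ and $r_*$, and we require $r_0\geq r_*$. Define
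$$\BB_{\tau,w}(c)\ :=\ \{\omega\in\Sigma_{\tau,w}(c)\mid h(\Phi_c(\omega))>s_*+1\}.$$

\medskip
\emph{Step 3: choosing the chambers.} Let $\nu$ be the $K$-invariant probability measure on the space of chambers. For each vertex $e$, choose $a_e\in G$ with $d(a_eo,x(e))\leq\kappa$. Give $e$ a random chamber with law $a_e\nu$, independently for different vertices. Let $\EE_\tau$ be the event that some $\BB_{\tau,w}(c)$ is not $\sqrt{r_\tau}$-sparse. It depends only on $c_\tau$.

Let $g$ be the random element that Proposition~\ref{sparse} provides for $x_\tau$ and $r_\tau$, independent of $c$. For each vertex $e$ of $\tau$, the element $a_e^{-1}ga_e$ lies in a fixed compact subset of $G$. The Radon--Nikodym derivatives of $\nu$ under a compact set are bounded above and below. So, for each fixed $g$, the law of $c_\tau$ is at most $C$ times the law of $gc_\tau$. Averaging over $g$,
$$\mathbb P(c\in\EE_\tau)\ \leq\ C\,\mathbb P(gc\in\EE_\tau).$$

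Now fix $c$ and let $g$ vary. For $\omega=(t,y)\in\Omega_\tau$ and $q=q_{c_\tau}(\beta(\omega))$, we have
$$\Phi_{gc}(\omega)=\exp_{x(t)}gq,\qquad g\Phi_c(\omega)=\exp_{gx(t)}gq.$$
These points are at most 1 apart, by (\ref{exp}). Hence
$$\BB_{\tau,w}(gc)\ \subset\ \{\omega\in\Sigma_{\tau,w}(c)\mid h(g\Phi_c(\omega))>s_*\}.$$
Proposition~\ref{sparse} applies to the right-hand side. By Fubini's theorem,
$$\mathbb P(c\in\EE_\tau)\ \leq\ C|W|^kr_0^{-1/4}.$$

Each $\EE_\tau$ is independent of the collection of $\EE_{\tau'}$ with $\tau'$ not a neighbour of $\tau$. The Lov\'asz Local Lemma \cite[Chapter 5]{AS} says that such events can all be avoided if each has probability at most $1/(3M_0)$. So, once $r_0$ is large, there is a $c$ for which every $\BB_{\tau,w}(c)$ is $\sqrt{r_\tau}$-sparse. Fix this $c$.

\medskip
\emph{Step 4: steering.} Colour the pairs $(\tau,w)$ greedily with $M$ colours, so that distinct pairs whose simplices are neighbours have different colours. Lemma~\ref{graph} gives a 1-Lipschitz function $u$ whose graph is at distance greater than 1 from every $\BB_{\tau,w}(c)$.

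If $t\in Q$ and $u(t)\neq0$, then $|u(t)|\leq\sqrt{r_\tau}$ for some $\tau$ within $\sqrt{r_\tau}$ of $t$. In that case $r(t)\geq r_\tau/2-\sqrt{r_\tau}\geq\sqrt{r_\tau}$. So the graph of $u$ over $Q$ lies in $\Omega$, and we may define
$$\Psi(t)\ :=\ \Phi_c(t,u(t)).$$
This map is $2L_1$-Lipschitz on each simplex, and so on $Q$. If $t\in\tau$, then $(t,u(t))$ is within 1 of a point of $\Sigma_\tau$, and that point lies in no $\BB_{\tau,w}(c)$. Therefore $h(\Psi(t))\leq s_*+1+L_1$ throughout $Q$.

It remains to correct the boundary values. For $t\in\partial Q$ we have $d(\Psi(t),x(t))\leq3PAr_0$. Attach a collar of width $r_0$ to $Q$, and map it by the geodesic homotopy from $\Psi|_{\partial Q}$ to $x|_{\partial Q}$. By convexity of the metric, this has Lipschitz constant at most $C(L_1+PA)$. Its depth is at most $s+3PAr_0$. The enlarged cube is at most three times as wide as $Q$, so rescaling it to $Q$ gives the required extension. \qed

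\section{Normal forms, grids and cones}

The applications all pass through an extension theorem.

\begin{thm}\label{extension}
There exists $L$, and for every $s\geq0$ there exists $s'$, such that every Lipschitz map $f$ from a non-empty subset $Y\subset\R^{k-1}$ to $X(s)$ extends to a map $\R^{k-1}\to X(s')$ with Lipschitz constant at most $L\,\Lip(f)$.
\end{thm}

\Proof This is the usual Whitney argument; compare \cite{LS}. As $X(s)$ is complete, we may assume $Y$ is closed. Triangulate its complement by simplices of finitely many shapes, with diameters comparable to their distances from $Y$. Send each vertex to the image of a nearest point of $Y$. Then extend over one skeleton at a time using Theorem~\ref{main}. There are $k-1$ steps. Each multiplies the Lipschitz constant by a bounded factor, and replaces the bound on depth by another that depends only on it.

The result is $C\,\Lip(f)$-Lipschitz on each simplex. It sends a point $t\notin Y$ to within $C\,\Lip(f)\,d(t,Y)$ of the image of a nearest point of $Y$. So it is Lipschitz on $\R^{k-1}$, with the constant claimed. \qed

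\begin{thm}\label{words}
Fix $N\geq 3$ and $c\geq 1$. There exists $L$ such that if $f:\Z^{N-3}\to\SL_N(\Z)$ sends adjacent points to matrices at word distance at most $c$, then there are words $w_y$ representing $f(y)$, of length at most $L\,\ell(f(y))$, such that $w_y$ and $w_{y'}$ synchronously $L$-fellow-travel whenever $y$ and $y'$ are adjacent.
\end{thm}

\Proof Here $k-1=N-2$. For $y\in\Z^{N-3}$, send $(y,0)$ to $o$, and send $(y,j)$ to $f(y)o$ for all integers $j\geq\ell(f(y))$. This map is $Cc$-Lipschitz, since $d(o,f(y)o)\leq Cj$ for such $j$. Extend it by Theorem~\ref{extension}.

For each $j\geq0$, choose $g(y,j)\in\SL_N(\Z)$ with $g(y,j)o$ within $s'$ of the image of $(y,j)$. Take $g(y,0)=1$, and $g(y,j)=f(y)$ for $j\geq\ell(f(y))$. As the action on $X$ is proper, the values of $g$ at adjacent points are at bounded word distance.

There are relations of lengths 2 and 5 among the $e_{ij}^{\pm1}$. So by padding, all the elements $g(y,j)^{-1}g(y,j+1)$ can be written as words of one and the same length $L'$. Let $w_y$ be the product of these words over $0\leq j<\ell(f(y))$. It has length $L'\ell(f(y))$ and is at $g(y,j)$ at time $jL'$, so these words fellow-travel as claimed. \qed

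\begin{cor}\label{consequences}
\emph{(i)} There are a finite set $\Theta\subset\Lambda^{-1}\Lambda$ and a constant $L$ such that any $\gamma,\gamma'\in\Lambda$ are joined within $\Lambda$ by at most $L(1+d(\gamma o,\gamma'o))$ right multiplications by elements of $\Theta$.

\emph{(ii)} If $\Lambda$ is a group and $k\geq3$, there exists $L$ such that every loop of length $n$ in its Cayley graph is the base of an $n\times n$ grid of elements of $\Lambda$, constant on its other three sides, in which neighbours are at word distance at most $L$.

\emph{(iii)} Every asymptotic cone of $\Lambda o$ is Lipschitz $(k-2)$-connected.
\end{cor}

\Proof For (i), join $\gamma o$ to $\gamma'o$ by a path in $X(s')$ of length at most $L\,d(\gamma o,\gamma'o)$. Approximate points at unit intervals along it by points of $\Lambda o$. Successive elements differ by members of $\Theta:=\{g\in\Lambda^{-1}\Lambda\mid|g|\leq2s'+1\}$. This set is finite because $\GG(F)$ is discrete in $\GG(\A)$ and $U$ is compact.

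For (ii), note that $\Lambda$ is finitely generated by (i). Apply Theorem~\ref{extension} to the integer points on the boundary of $[0,n]^2$. Then approximate the images of the interior integer points by points of $\Lambda o$.

For (iii), take scaling factors $d_j\to\infty$, an ultrafilter, and a non-constant Lipschitz map $f$ from $S^n$ to the cone, with $n\leq k-2$. Choose representing sequences for its values on a countable dense set. A diagonal argument gives finite subsets $Y_j$, exhausting that set along the ultrafilter, on which the $j$-th terms define a $2d_j\Lip(f)$-Lipschitz map to $\Lambda o$. Extend these maps by Theorem~\ref{extension}. The extensions lie in $X(s')$ with $s'$ independent of $j$. So their ultralimit takes values in the cone of $\Lambda o$. It extends $f$ and is $2L\,\Lip(f)$-Lipschitz. \qed

\section{Failure at the rank}\label{sharp section}

The range of dimensions in Theorem~\ref{main} cannot be enlarged. As in \cite{LY}, we use a sphere in a flat through a deep point.

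\begin{thm}\label{sharp}
There exists $s$ such that, for all $s'$ and $L$, some Lipschitz map $f:S^{k-1}\to X(s)$ has no extension $B^k\to X(s')$ with Lipschitz constant at most $L\,\Lip(f)$.
\end{thm}

\Proof Strong approximation gives $\GG(\A)=\GG(F)(G\times U)$. So if $h$ were bounded, $Z$ would be compact, which it is not, as $\GG$ is isotropic. Hence for every large $r$ there is a point $x_0$ with $h(x_0)=r$. Identify a maximal flat through $x_0$ with $\R^k$, taking $x_0$ as the origin.

Fix $A\geq\max\{A_0,1\}$. For $|t|=r$ and $|y|\leq r$, put $y_{(t,y)}:=A(2r+y)t/r$. On a maximal 1-separated set of such pairs, this family satisfies (\ref{family}) with a constant independent of $r$. Apply Proposition~\ref{sparse}, and then Lemma~\ref{graph} with $M=1$. We get $g\in G$ and a 1-Lipschitz function $u$ with $|u|\leq\sqrt r$ such that
$$f(t)\ :=\ g\,y_{(t,u(t))}$$
is a $C$-Lipschitz map from the sphere of radius $r$ to $X(s)$, where $s$ does not depend on $r$. It lies in a flat $E$, at distance at least $r$ from the point $gx_0$, and has degree one about that point. Also $h(gx_0)\geq r-1$.

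Suppose $\bar f$ is an $L'$-Lipschitz extension to the ball of radius $r$, with values in $X(s')$. We show that $L'\geq r^{1/k}/C$ when $r$ is large in terms of $s'$, which proves the theorem.

Let $p:X\to E$ be the nearest-point projection. The image of $p\circ\bar f$ contains the ball $E_0\subset E$ of radius $r/3$ about $gx_0$. A point of $X(s')$ that projects into $E_0$ is at distance at least $r/2$ from $E$. Write $X=X_\infty\times X_{\rm b}$ for the product of the symmetric spaces times the product of the buildings, and split $E$ and $p$ accordingly.

In a building, a point outside an apartment cannot project to the interior of a top-dimensional cell of that apartment, since such a cell is open in the building. So for almost every point of $E_0$, all its preimages in $X(s')$ have their $X_\infty$-coordinate at distance at least $r/2$ from $E_\infty$. If $X_\infty$ is a point, this is already a contradiction.

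Otherwise, take a Cartan decomposition $\mathfrak k\oplus\mathfrak p$ for $X_\infty$, with $\fa_\infty\subset\mathfrak p$ tangent to $E_\infty$ at a base point $o_\infty$. Let $\Pi:\mathfrak p\to\fa_\infty$ be the orthogonal projection. For $H\in\fa_\infty$ and $Y\in\mathfrak p$ orthogonal to $\fa_\infty$, the map $p_\infty$ sends $\exp(H)\exp(Y)o_\infty$ to $\exp(H)o_\infty$. Let $D$ be the non-negative square root of $(\mathrm{ad}\,Y)^2$ on $\mathfrak p$. A variation $(H',Y')$ of $(H,Y)$ gives the tangent vector
$$\xi\ =\ \cosh(D)\,H'+\frac{\sinh D}{D}\,Y'.$$
Solving for $H'$, we find
$$dp_\infty(\xi)\ =\ J^{-1}\,\Pi\,\frac{D}{\sinh D}\,\xi,\qquad\text{where }J:=\Pi\,D\coth(D)\big|_{\fa_\infty}.$$
The operator $D/\sinh D$ is a contraction, and $J$ is symmetric with $J\geq1$. For an orthonormal basis $(H_i)$ of $\fa_\infty$,
$$\mathrm{tr}\,J\ \geq\ \sum_i\langle DH_i,H_i\rangle\ \geq\ \frac1{\|D\|}\sum_i\bigl|[Y,H_i]\bigr|^2\ \geq\ \frac{|Y|}{C},$$
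because $\fa_\infty$ is maximal abelian in $\mathfrak p$. Hence $\det J\geq|Y|/C$.

Now $p\circ\bar f$ is an $L'$-Lipschitz map to $X_\infty\times E_{\rm b}$ followed by $p_\infty\times\mathrm{id}$. So its Jacobian is at most $CL'^k/r$ wherever $|Y|\geq r/2$. The area formula gives $\mathrm{vol}(E_0)\leq CL'^kr^{k-1}$, and therefore $L'^k\geq r/C$. \qed

This also shows that Theorem~\ref{words} fails for $\Z^{N-2}$ when $c$ is large. Translate the sphere above so that it passes near $o$. Parametrize it by an $(N-2)$-cube of side $r$ whose boundary is collapsed to a point, and approximate at the integer points. This gives a family of matrices that equals the identity outside the cube. Fellow-travelling words of linear length would map the integer points of an $(N-1)$-cube of side $O(r)$ to the orbit, with neighbours a bounded distance apart. Filling in the unit cubes and a collar along geodesics would then give an extension that the proof of Theorem~\ref{sharp} rules out.

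\end{document}
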